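\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[hcentering,top=1.4in,total={5.9in,8.3in}]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
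\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Symp}{\operatorname{Symp}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\Br}{\operatorname{Br}}

\begin{document}

\title[Fillings of planar spinal open books]{Fillings of planar spinal open books and their symplectomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Min, Roy and Wang showed that a minimal strong filling of a planar spinal open book can be deformed to a nearly Lefschetz fibration. We strengthen this to a classification up to symplectomorphism. Every weak filling that is exact on the spine, minimal or not, determines its fibration uniquely up to isotopy. The fibration and the cohomology class of the symplectic form are complete invariants of the completed filling, and we determine which pairs occur. The condition on the spine is sharp. We also compute the compactly supported symplectic mapping class group of every such filling. It is a group of automorphisms of the fibration modulo three kinds of relations, which come from collisions of singular and exotic fibers. As an application, we obtain a formula for this group in terms of braids for every Stein filling of a planar contact $3$-manifold.
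\end{abstract}

\maketitle
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%

A symplectic $4$-manifold that contains one suitable holomorphic curve of genus zero tends to be swept out by such curves. Starting with Gromov \cite{Gro} and McDuff \cite{McD}, this principle has given a precise picture of closed ruled surfaces. Their symplectic forms are determined up to diffeomorphism by their cohomology classes \cite{LM}, and much is known about their symplectomorphism groups \cite{AM,LLW}. For fillings of contact $3$-manifolds, the same principle has mostly produced classifications up to deformation. A deformation class forgets the periods of the symplectic form, and it does not determine the symplectomorphism group.

This paper recovers both kinds of information for contact manifolds supported by planar spinal open books. Earlier results are recalled in \S\ref{subsec:past}, and the new ones are stated in \S\ref{subsec:main}.

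\subsection{Scientific context}
Wendl \cite{Wen} proved that a minimal strong filling of a planar open book deforms to an allowable Lefschetz fibration over the disk, and Niederkr\"uger--Wendl \cite{NW} extended this to weak fillings. Lisi, Van Horn-Morris and Wendl \cite{LVW1,LVW2} introduced spinal open books. For planar ones that are Lefschetz-amenable, they obtained bijections between Lefschetz fibrations and deformation classes of Stein, Liouville and minimal strong fillings. They also showed that weak fillings which are exact on the spine deform to strong fillings. Without amenability, their holomorphic foliations may contain exotic fibers.

Compactly supported symplectomorphism groups have been computed for particular fillings, among them $\R^4$ \cite{Gro}, $T^*S^2$ \cite{Sei}, $T^*T^2$ \cite{Wen}, and $T^*\R P^2$ and the $A_m$ Milnor fibers \cite{Eva,Wu}. There is also a general source of symplectomorphisms: a braid that stabilizes the monodromy of a Lefschetz fibration or pencil lifts to the total space. This homomorphism, and elements of its kernel, are discussed in \cite{Aur} and \cite[\S10]{AMP}, following ideas of Donaldson and Seidel.

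\subsection{Past structural theorems for planar spinal open books}\label{subsec:past}
Min, Roy and Wang found the local model of an exotic fiber and used it to remove the amenability hypothesis.

\begin{theorem}[\cite{MRW}]\label{thm:MRW}
Up to symplectic deformation, each minimal strong filling of a planar spinal open book is a positive allowable nearly Lefschetz fibration, that is, the exterior of a positive multisection in a Lefschetz fibration.
\end{theorem}

Breen, Roy and Wang then supplied the Stein structures.

\begin{theorem}[\cite{BRW}, see also \cite{MRW2}]\label{thm:BRW}
Positive allowable nearly Lefschetz fibrations carry canonical Stein structures. Hence each minimal strong filling of a planar spinal open book is symplectic deformation equivalent to a Stein filling.
\end{theorem}

They also proved that, for planar fibers, this Stein structure is determined up to homotopy by its symplectic deformation class. All of these statements concern deformation classes, and no one-to-one correspondence is claimed in \cite{MRW,MRW2}. They leave open when two non-exact fillings are symplectomorphic, and what the symplectomorphisms of a filling are.

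\subsection{Main results}\label{subsec:main}
Throughout, $(M,\xi)$ is a closed connected contact $3$-manifold with a fixed supporting planar spinal open book. Fillings are connected and come with an identification $\partial W=M$. Cohomology has real coefficients.

Capping off the spine embeds $W$ in a compact manifold $X$, as the exterior of a surface $S$. A \textbf{ruling} of $W$ is a Lefschetz fibration $\Pi\colon X\to B$ with sphere fibers that extends the capped pages and has $S$ as a positive multisection (Definition~\ref{def:ruling}). In other words, it is a nearly Lefschetz fibration on $W$ with its fibers capped off. A class $a\in H^2(W)=H^2(X\setminus S)$ is \textbf{admissible} for $\Pi$ if it vanishes on the spine and is positive on each fiber component that misses $S$. The ruling is \textbf{allowable} if there is no such component. Finally, an \textbf{isomorphism} of completed fillings is a symplectomorphism that extends smoothly by the identity of $M$ at infinity (\S\ref{subsec:completions}).

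\begin{mainthm}\label{thm:A}
Each weak filling $(W,\omega)$ of $(M,\xi)$ that is exact on the spine determines a ruling $\Pi_\omega$, unique up to isotopy, with the following properties.
\begin{enumerate}
\item Fix $W$ and a class $a\in H^2(W)$ vanishing on the spine. Then $\omega\mapsto\Pi_\omega$ is a bijection from the path components of the space of weak filling forms in the class $a$ to the isotopy classes of rulings for which $a$ is admissible.
\item The map $(W,\omega)\mapsto(W,\Pi_\omega,[\omega])$ is a bijection from weak fillings that are exact on the spine, up to isomorphism of their completions, to triples $(W,\Pi,a)$ with $a$ admissible for $\Pi$, up to isotopy of $\Pi$ and diffeomorphism relative to $M$.
\item Two forms on $W$ are joined through weak fillings that are exact on the spine if and only if their rulings are isotopic. The filling is minimal if and only if its ruling is allowable.
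\end{enumerate}
\end{mainthm}

So every class vanishing on the spine occurs in the deformation class of a minimal filling, and it occurs in only one way. Together with Theorem~\ref{thm:BRW}, this identifies the symplectic forms themselves as magnetic twists of Stein forms.

\begin{corollary}\label{cor:magnetic}
Let $(W,\omega)$ be a minimal weak filling that is exact on the spine. There is a Stein filling $(W,\omega_{\rm St})$ such that, for any closed form $\zeta$ cohomologous to $\omega$ and all large $R$, the completions of $(W,\omega)$ and $(W,R\omega_{\rm St}+\zeta)$ are isomorphic.
\end{corollary}

Theorem~\ref{thm:A} covers every boundary cohomology class for which a statement of this kind can hold.

\begin{mainthm}\label{thm:B}
Let $\Omega\in H^2(M)$ be the boundary class of some weak filling, and suppose $\Omega$ is nonzero on the spine. Then there are minimal weak fillings with boundary class $\Omega$ and arbitrarily large $b_2^+>0$. They admit no ruling and are not deformation equivalent to strong fillings.
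\end{mainthm}

For example, Theorem~\ref{thm:B} applies to the Stein fillable $T^3$ and the class of a product form on $T^2\times\bD^2$.

We turn to symplectomorphisms. Let $\Gamma(\Pi,a)$ be the group of automorphisms of the ruling that respect the boundary and the class $a$, up to isotopy through such automorphisms. The precise definition is in \S\ref{subsec:rulings}. Let $\Delta\subset B$ be the set of singular and exotic values. Two points of $\Delta$ can collide in three ways: two nodes or branch points can enter the same fiber, two branch points can merge, or a branch point can merge with a node. Going once around such a collision gives an element of $\Gamma(\Pi,a)$. It covers $\sigma^2$, $\sigma^3$ or $\sigma^4$ respectively, where $\sigma$ is the half twist of the two points. Let $\Lambda(\Pi,a)$ be the subgroup generated by the collisions at which $a$ remains admissible. This last condition matters only when two nodes cut off a sphere that misses $S$.

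\begin{mainthm}\label{thm:C}
Let $(W,\omega)$ be a weak filling that is exact on the spine, and put $\Pi=\Pi_\omega$ and $a=[\omega]$. Then $\Lambda(\Pi,a)$ is normal, and
\[
\pi_0\Symp_c(\widehat W,\widehat\omega)\;\cong\;\Gamma(\Pi,a)/\Lambda(\Pi,a).
\]
If $(W,\omega)$ is minimal and the pages have at least three boundary components, then $\Gamma(\Pi,a)$ embeds in the mapping class group $\Mod(B,\Delta)$ relative to $\partial B$.
\end{mainthm}

\begin{remark}
To forget the identification $\partial W=M$ in Theorem~\ref{thm:A}, one must further divide by the contactomorphisms of $(M,\xi)$. We do not compute that action, nor the higher homotopy groups of $\Symp_c$.
\end{remark}

The proofs use closed holomorphic spheres only. The cap comes from \cite{LVW1}, and its use to produce a ruling of a single filling is due to Lisi and Wendl \cite{LW}. The idea of stratifying a space of almost complex structures is taken from \cite{AM,LLW}. The main work here is to control rulings in families with up to two parameters, including their smooth local models. Theorems~\ref{thm:MRW} and~\ref{thm:BRW} are used only for Corollary~\ref{cor:magnetic}.

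\subsection{Symplectomorphisms of fillings of planar open books}
For ordinary open books, Theorem~\ref{thm:C} becomes a statement about braids. After a stabilization we may assume that the page has at least three boundary components.

\begin{theorem}\label{thm:planar}
Let $W\to\bD^2$ be an allowable Lefschetz fibration with its usual exact symplectic form. Suppose its fiber is planar with at least three boundary components, and let $c_1,\dots,c_m$ be its vanishing cycles. Then
\[
\pi_0\Symp_c(\widehat W)\;\cong\;\Stab(c_1,\dots,c_m)\big/\langle\sigma_\delta^2\rangle .
\]
Here the stabilizer is taken for the Hurwitz action of the braid group $\Br_m$, and $\sigma_\delta$ runs over the half twists along arcs $\delta$ whose two vanishing cycles, transported along $\delta$, are disjoint and not isotopic.

In particular, if the $c_i$ are pairwise disjoint and fall into isotopy classes of sizes $m_1,\dots,m_r$, then $\pi_0\Symp_c(\widehat W)\cong\Br_{m_1}\times\dots\times\Br_{m_r}$.
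\end{theorem}

The last statement contains the computation of $\pi_0\Symp_c$ for the $A_m$ Milnor fibers in \cite{Eva,Wu}.

\subsection{Organization}
In \S\ref{sec:top} we set up completions, the cap and rulings, and compare forms on $W$ with forms on $X$. The facts about holomorphic spheres are collected in \S\ref{sec:curves}. In \S\ref{sec:families} we pass from families of symplectic forms to families of rulings. In \S\ref{sec:construction} we go in the other direction and prove Theorem~\ref{thm:B}. The remaining results are proved in \S\ref{sec:classification}.

%%%%%%%%%%%%%%%%%%%%%%%%
\section{Background: Contact and symplectic topology}\label{sec:top}
%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Families}\label{subsec:families}
We study all spaces through smooth families parametrized by compact manifolds with corners. When a condition is imposed near a subset, the neighborhood must be independent of the parameter. To show that an inclusion is a weak equivalence, we take a family over a disk with boundary in the subspace and deform it into the subspace, keeping its boundary there.

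If a group $G$ acts on $\cZ$, let $\pi_1^G(\cZ,z)$ be the group of homotopy classes of pairs consisting of $g\in G$ and a path from $z$ to $gz$. It fits in an exact sequence
\[
\pi_1G\to\pi_1\cZ\to\pi_1^G(\cZ,z)\to\pi_0G\to\pi_0\cZ .
\]
So it is unchanged by equivariant weak equivalences of $G$ or of $\cZ$. If an invariant inclusion $\cZ\subset\cZ'$ is bijective on $\pi_0$ and surjective on $\pi_1$, then $\pi_1^G(\cZ)\to\pi_1^G(\cZ')$ is onto, and its kernel is the image of $\ker(\pi_1\cZ\to\pi_1\cZ')$. If the orbit map has the homotopy lifting property, then $\pi_1^G(\cZ,z)=\pi_0\Stab(z)$.

\subsection{Weak fillings and completions}\label{subsec:completions}
A \textbf{weak filling} is a compact symplectic manifold $(W,\omega)$ with oriented boundary $M$ and $\omega|_\xi>0$. Write $\omega_M=\omega|_{TM}$. For $A\subset H^2(W)$, let $\cW(A)$ be the space of weak filling forms on $W$ with class in $A$. Fix a contact form $\alpha$ for $\xi$ and a collar coordinate $t\le0$. We use two standard operations.

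\smallskip\noindent\textbf{(G) Changing the germ.}
The germs along $M$ of symplectic forms with a given orientation and a given restriction to $TM$ form a convex set. By Moser's argument, a family of forms can therefore be given any family of germs with the same restrictions. This is done by isotopies that fix $M$ pointwise and are trivial for members that already have the desired germ.

In particular we may assume $\omega=\omega_M+d(t\alpha)$ near $M$. The same formula on $[0,\infty)\times M$ defines the \textbf{completion} $(\widehat W,\widehat\omega)$. For a strong filling it is symplectomorphic to the usual completion. Put $W_T=\{t\le T\}$. An \textbf{isomorphism} of completions is a symplectomorphism that extends, in the coordinate $1/t$, to a diffeomorphism equal to the identity on $\{t=\infty\}\times M$.

\smallskip\noindent\textbf{(C) Cutting off} (compare \cite{Eli,NW}).
Let $\gamma$ be a $1$-form on $M$, and let $\rho$ be a smooth function equal to $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. For large $T$, the forms
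\[
\widehat\omega-\tau\,d\big(\rho(t/T)\gamma\big),\qquad 0\le\tau\le1,
\]
are symplectic and positive on $\xi$ in each level. Indeed, for $t\ge T$ they have the shape $dt\wedge(\alpha+O(1/T))+t(d\alpha+O(1/T))$. Lengthening $W$ to $W_{3T}$ and then increasing $\tau$ deforms the filling, within its cohomology class, to one with boundary form $\omega_M-d\gamma+3Td\alpha$. One value of $T$ works for a whole family.

\begin{lemma}\label{lem:completion}
Two weak fillings $(W,\omega)$ and $(W',\omega')$ have isomorphic completions if and only if some diffeomorphism relative to $M$ pulls $\omega'$ back into the path component of $\omega$ in $\cW(\{[\omega]\})$.
\end{lemma}

\begin{proof}
Given a path $\omega_\tau$ with constant class, write $\frac{d}{d\tau}\widehat\omega_\tau=d\gamma_\tau$, with $\gamma_\tau$ pulled back from $M$ on the end. There the Moser vector field is $f\partial_t+w$, where $w\in\xi$ and
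\[
\iota_w(\omega_{\tau,M}+t\,d\alpha)|_\xi=-\gamma_\tau|_\xi,\qquad f=-\gamma_\tau(R_\alpha)-\omega_{\tau,M}(w,R_\alpha),
\]
with $R_\alpha$ the Reeb field. In the coordinate $1/t$ this field extends smoothly by zero at infinity. Its flow is the required isomorphism.

Conversely, an isomorphism restricts on $\{T\}\times M$ to $x\mapsto(Th_T(x),\phi_T(x))$. As $T\to\infty$, the map $\phi_T$ tends smoothly to the identity and $h_T$ tends to a positive function. Such an embedding pulls $\widehat\omega'$ back to $\phi_T^*\omega'_M+T\,d(h_T\phi_T^*\alpha)$. For large $T$, this form stays positive on $\xi$ while we deform $\phi_T$ to the identity and $h_T$ linearly to $1$. Extend this isotopy to embeddings $W_T\to\widehat W'$. The pullbacks of $\widehat\omega'$ form a path of cohomologous weak fillings from $W_T$ to $W'_T$. Now shorten both collars.
\end{proof}

Let $G$ be the group of diffeomorphisms of $W$ equal to the identity near $M$. For $a=[\zeta]\in H^2(W)$, let $G_a$ consist of those $g$ with $[g^*\zeta-\zeta]=0$ in $H^2(W,M)$. This subgroup is a union of components. It is all of $G$ if $a=0$, and it is the stabilizer of $a$ if $b_1(M)=0$.

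\begin{lemma}\label{lem:moser}
For $a=[\omega]$, we have $\pi_0\Symp_c(\widehat W,\widehat\omega)\cong\pi_1^{G_a}(\cW(\{a\}),\omega)$.
\end{lemma}

\begin{proof}
Let $\cS$ be the space of symplectic forms $\widehat\omega+d\gamma$ with $\gamma$ compactly supported. Compressing the end shows that the group of compactly supported diffeomorphisms preserving $\cS$ is weakly equivalent to its subgroup $G_a$. Its orbit map has the homotopy lifting property by Moser's theorem. Thus $\pi_0\Symp_c=\pi_1^{G_a}(\cS,\widehat\omega)$.

Let $\cW^+$ consist of the pairs $(T,\omega')$, where $T\ge0$ and $\omega'$ is a weak filling form on $W_T$ in the class $a$. Let $\cS^+$ be the subspace where $\omega'=\widehat\omega+d\gamma$ with $\gamma=0$ near $\partial W_T$. We have equivariant maps
\[
\cS\longleftarrow\cS^+\subset\cW^+\supset\cW(\{a\}).
\]
The outer two are weak equivalences, since $T$ is a contractible choice. For the middle one, use (G) to write the completions of a family in $\cW^+$ as $\widehat\omega+d\gamma$, with $\gamma$ pulled back from $M$ on the end. We can take $\gamma=0$ there for the boundary members, which lie in $\cS^+$. Then (C) moves the family into $\cS^+$ and keeps its boundary in $\cS^+$.
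\end{proof}

\subsection{Spinal open books and the spine removal cap}\label{subsec:cap}
A \textbf{spinal open book} \cite{LVW1} splits $M$ into a \textbf{spine} $\Sigma\times S^1$ and a \textbf{paper} $M_P$. Here $\Sigma$ is a compact oriented surface without closed components. The paper is a bundle $p\colon M_P\to C$ over a closed oriented $1$-manifold. Its fibers, the \textbf{pages}, are connected and have nonempty boundary made of circles $\{z\}\times S^1$ with $z\in\partial\Sigma$. A \textbf{Giroux form} is a contact form whose differential is positive on the interiors of the pages and whose Reeb field is positively tangent to the circles of the spine. Its kernel, the supported contact structure, is unique up to isotopy \cite{LVW1}. We assume that all pages have genus zero.

Let $(r,\theta)$ be polar coordinates on the unit disk $\bD$. Capping the pages gives an $S^2$-bundle $p\colon Y=M_P\cup(\partial\Sigma\times\bD)\to C$. Using a collar $[-2,0]_s\times\partial\Sigma$ in $\Sigma$, form
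\[
U=([-2,0]_s\times Y)\cup(\Sigma\times\bD),\qquad S=\Sigma\times\{0\}.
\]
For $0<\epsilon\le1$, let $H_\epsilon$ be the set $\{s\ge-\epsilon\}\cup\{r\le\epsilon/2\}$, with its corner rounded along a monotone curve in the $(s,r)$-plane that scales with $\epsilon$. Its inner boundary $M_\epsilon$ is a copy of $M$.

Choose a positive $1$-form $d\varphi$ on $C$. Let $\beta$ be a $1$-form on $U$ that equals $e^sp^*d\varphi$ on $[-2,0]\times Y$ and, on $\Sigma\times\bD$, is a primitive of an area form on $\Sigma$. Let $\mu$ be a $1$-form on $Y\setminus\partial S$ that equals $(r^2-2)d\theta$ on the solid tori and has $d\mu>0$ on the fibers of $p$. Such a form exists on each page because its boundary integral is positive, and we patch these using a partition of unity on $C$. Extend $\mu$ to $U\setminus S$ by pullback and by the same formula. Then $d\mu$ is smooth on $U$.

Scale $d\varphi$ and $\beta$ so that $(e^sp^*d\varphi+\kappa\mu)\wedge d\mu>0$ on $M_P$ for $s\in[-2,0]$ and $\kappa\in[0,1]$. For $K\ge1$, the form
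\[
\alpha_{\epsilon,K}=(K\beta+\mu)|_{M_\epsilon}
\]
is then a Giroux form. The contact condition holds over $M_P$ by this scaling. It holds in $\Sigma\times\bD$ because the Liouville field there decreases $r$ and increases $s$. We identify $(M,\xi)$ with $(M_1,\ker\alpha_{1,1})$ and put
\[
X=W\cup_MH_1,\qquad \partial X=\{0\}\times Y .
\]

A class $a\in H^2(W)$ that vanishes on the spine is represented on $M$ by a closed form $\eta_a$ supported in the interior of $M_P$. Choose $\eta_a$ to depend linearly on $a|_M$, and extend it to $U$ by pullback and by zero.

From now on, $A$ is a compact convex set of such classes. If $c_A$ is large, then for $a\in A$ and $k\ge c\ge c_A$ the form
\[
\omega_{a,k,c}=\eta_a+k\,d\beta+c\,d\mu
\]
is symplectic on $U$, positive on the spheres $\{s\}\times p^{-1}(z)$, and positive on every $\ker\alpha_{\epsilon,k/c}$. This follows from the inequality above, since $\eta_a/c$ is small.

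\begin{definition}
Let $\cX(A)$ be the space of symplectic forms $\omega$ on $X$ such that $a=[\omega|_W]$ lies in $A$ and, for some $k\ge c\ge c_A$,
\begin{enumerate}
\item $\omega=\omega_{a,k,c}$ near $\partial X$;
\item $\omega$ is positive on $S$ and gives each component of $S$ the same area as $k\,d\beta$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:cap}
The spaces $\cW(A)$ and $\cX(A)$ are joined by a chain of weak equivalences, natural under diffeomorphisms that are the identity near $M$.
\end{proposition}

\begin{proof}
Let $\cX'\subset\cX(A)$ be the subspace where $\omega=\omega_{a,k,c}$ near $S\cup\partial X$. A family in $\cX(A)$ is moved into $\cX'$ by three isotopies of $(X,S)$. First, Moser's theorem on $S$ makes $\omega|_{TS}$ standard. Next, a shear and a positive rescaling of the normal directions make $\omega$ standard on $TX|_S$. Last, we apply Moser's argument near $S$ with the radial primitive. Each step is trivial near $\partial X$ and for members of $\cX'$. So this inclusion is a weak equivalence.

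Let $\cX''$ consist of the pairs $(\epsilon,\omega)$ with $\omega\in\cX'$ standard near $H_\epsilon$. Forgetting $\epsilon$ is a weak equivalence.

Let $\cW''$ consist of the triples $(\epsilon,K,\omega)$, where $K\geq1$ and $\omega$ makes $X\setminus\operatorname{int}H_\epsilon$ a weak filling of $\ker\alpha_{\epsilon,K}$ with class $a\in A$. By Gray's theorem, $\cW''$ is equivalent to its subspace $\cW(A)=\{\epsilon=K=1\}$. Let $\cW'\subset\cW''$ be the subspace where the boundary form is $\eta_a+c\,d\alpha_{\epsilon,K}$ for some $c\ge c_A$. Operation (C), with $d\gamma=\omega_M-\eta_a$, moves any family into $\cW'$ and keeps members of $\cW'$ there. Finally, restriction identifies $\cX''$ with the subspace of $\cW'$ where the whole germ along $M_\epsilon$ is $\omega_{a,Kc,c}$. This inclusion is a weak equivalence by (G).
\end{proof}

Consider the diffeomorphisms of $(X,S)$ that equal the identity near $\partial X$. Let $\cG$ and $\cG_a$ be the unions of the components of this group that meet $G$ and $G_a$, respectively. Up to homotopy, the germ of such a map along $S$ consists of a diffeomorphism of $\Sigma$ and a map $\Sigma\to S^1$, both relative to $\partial\Sigma$. Both of these spaces have contractible components (see \cite{ES}). By isotopy extension, $G\subset\cG$ and $G_a\subset\cG_a$ are weak equivalences.

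\subsection{Rulings and collisions}\label{subsec:rulings}
All charts in this subsection preserve orientations.

\begin{definition}\label{def:ruling}
A \textbf{ruling} is a smooth map $\Pi\colon X\to B$ onto a compact oriented surface with $\partial B=C$, whose regular fibers are spheres, such that:
\begin{enumerate}
\item near $\partial X=\Pi^{-1}(\partial B)$ we have $\Pi=(s,p)$;
\item each critical point, or \textbf{node}, lies off $S$ and has charts in which $\Pi(x,y)=xy$;
\item $\Pi|_S$ is an orientation preserving local diffeomorphism, except at finitely many \textbf{branch points}, which have charts in which $S=\{x=0\}$ and $\Pi=x+y^2$;
\item the nodes and branch points, together called \textbf{special points}, lie in distinct fibers.
\end{enumerate}
Rulings that differ by a diffeomorphism of the base are identified. In a \textbf{family} of rulings we require that the charts can be chosen, locally, to depend smoothly on the parameter. Rulings joined by a path are \textbf{isotopic}.
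\end{definition}

Condition (3) says that $S$ is a positive multisection \cite{BH}. The fibers through the branch points are the exotic fibers of \cite{MRW}. Let $\cR(A)$ be the space of rulings for which some class in $A$ is admissible, and let
\[
\Gamma(\Pi,a)=\pi_0\{g\in\cG_a : g\text{ preserves the ruling }\Pi\}.
\]

\begin{lemma}\label{lem:ehresmann}
Every isotopy of rulings is induced by an isotopy in $\cG$, and the same holds with parameters. In particular $\pi_1^{\cG_a}(\cR(\{a\}),\Pi)=\Gamma(\Pi,a)$.
\end{lemma}

\begin{proof}
Lift the time direction to the family of bases so that it is constant in the collar and in the charts at the special values. Lift the result to $X$ locally. In the collar and the model charts take the constant lift. Near other points of $S$ take a lift tangent to $S$. Elsewhere take any lift. Patch by partitions of unity, first on $X$ and then in the parameters, and integrate.
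\end{proof}

\begin{remark}[Rescaling]\label{rem:rescale}
At a node, the limits of tangent planes to fibers are the complex lines of the chart. They determine the complex structure $i$ on the tangent space there.

The \textbf{linear symmetries} of the local models are $(x,y)\mapsto(vx,wy)$ at a node and $(x,y)\mapsto(v^2x,vy)$ at a branch point, with $v,w\in\C^*$. At a node, consider germs of diffeomorphisms that preserve each axis and have complex linear differential. At a branch point, consider germs that preserve the oriented surfaces $\{x=0\}$ and $\{x=-y^2\}$. Conjugating by the symmetries with $v=w\to0^+$ deforms each such germ to a linear symmetry. Indeed, in the second case the limit is $(Lx,L'y)$, with $L,L'$ real linear and $L(y^2)=(L'y)^2$, and this forces $L'$ to be complex linear. An automorphism of the local model remains an automorphism during the deformation.
\end{remark}

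\begin{definition}\label{def:collision}
A \textbf{degenerate ruling} $\Pi_0$ satisfies Definition~\ref{def:ruling} with exactly one of the following exceptions. In each case we define its \textbf{unfolding} $\Pi_u$, for small $u\in\C$, using a cutoff $\rho$ that is supported in the chart and equals $1$ near its origin.
\begin{enumerate}[(i)]
\item One fiber contains two special points. In a chart at one of them, $\Pi_u=\Pi_0+u\rho$.
\item At one point, $S=\{x=0\}$ and $\Pi_0=x+y^3$. Here $\Pi_u=\Pi_0+u\rho y$.
\item At one node, $S=\{x=y\}$ and $\Pi_0=xy$. Here $\Pi_u=\Pi_0+u\rho x$.
\end{enumerate}
In (ii) and (iii), the fiber contains no other special point.
\end{definition}

For small $u\ne0$ the map $\Pi_u$ is a ruling. Its two nearby special values differ by a constant multiple of $u$, $u^{3/2}$ or $u^2$, respectively. So the monodromy around a circle $|u|=\delta$ covers $\sigma^2$, $\sigma^3$ or $\sigma^4$. Admissibility of $a$ for $\Pi_0$ is defined as for rulings. The group $\Lambda(\Pi,a)\subset\Gamma(\Pi,a)$ is generated by these monodromies, for all $\Pi_0$ for which $a$ is admissible, transported along all isotopies from $\Pi_\delta$ to $\Pi$.

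A $2$-form is \textbf{compatible} with a possibly degenerate ruling if it is positive on the fibers at regular points and tames $i$ at each node. A form compatible with $\Pi_0$ is compatible with $\Pi_u$ for small $u$.

%%%%%%%%%%%%%%%%%%%%%%%%
\section{Background: Pseudoholomorphic curves}\label{sec:curves}
%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Adapted almost complex structures}
Let $\cJ$ be the space of pairs $(\omega,J)$, where $\omega\in\cX(A)$ and $J$ is an $\omega$-tame almost complex structure for which $S$ and the spheres $\{s\}\times p^{-1}(z)$ near $\partial X$ are holomorphic. We often omit $\omega$. We call $J$ \textbf{adapted} to a ruling if it makes the fibers holomorphic and equals $i$ at the nodes.

\begin{lemma}\label{lem:J}
Two $\omega$-tame structures are joined by a canonical path of tame structures that preserves every tangent plane preserved by both.

Suppose a possibly degenerate ruling, compatible with $\omega\in\cX(A)$, is given near a compact set containing $\partial X$. Then the space of $J$ with $(\omega,J)\in\cJ$ that are adapted to it near that set is nonempty and weakly contractible. Such $J$ can be chosen smoothly in families and unfoldings, extending a given choice over the boundary of the family or at $u=0$. In particular $\cJ\to\cX(A)$ is a weak equivalence.
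\end{lemma}

\begin{proof}
The endomorphisms $Q$ with $\omega(v,Qv)>0$ for $v\ne0$ form an open convex cone, invariant under $Q\mapsto-Q^{-1}$. They have no real eigenvalues. Following Gompf \cite{Gom04}, let $j(Q)$ be the complex structure that acts by $\pm i$ on the generalized eigenspaces of $Q$ whose eigenvalues have imaginary part of sign $\pm$. Then
\[
j(Q)=\frac2\pi\int_0^\infty-(Q-t^2Q^{-1})^{-1}\,dt .
\]
The integrand lies in the cone, so $j(Q)$ is tame. Also $j(J)=J$, and $j(Q)$ preserves every $Q$-invariant subspace. Applying $j$ to convex combinations gives the paths and the contractibility. It also reduces existence to a local question.

Near a node, use $i$. Where only one plane is constrained, choose a compatible structure preserving it, and extend it as a constant in a chart that flattens the constraint.

Suppose $S$ meets the fiber transversely. In oriented bases of the two planes,
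\[
\omega=e^1\wedge e^2+f^1\wedge f^2+\textstyle\sum b_{ij}\,e^i\wedge f^j,
\]
and $\det b<1$ because the intersection is positive. Acting by $SL_2\times SL_2$, we can make $b$ diagonal with $|b_{11}+b_{22}|<2$. Then $Je_1=e_2$, $Jf_1=f_2$ defines a tame structure, and we extend it as before.

Suppose $S$ is tangent to the fiber. In the coordinates $(\Pi,y)$ we have $S=\{(h(y),y)\}$, with $h$ holomorphic and $h'(0)=0$. The $\omega$-orthogonal complement of the fiber at the origin is the graph of a real linear map $\ell$. Split each nearby tangent space into this graph and the vertical plane. Then $TS=\{(h'(y)v,L_yv)\}$, where $L_y=1-\ell\circ h'(y)$. So $J=i\oplus L_y\,i\,L_y^{-1}$ preserves $TS$ and the fibers, and it is tame at the origin.

These formulas depend smoothly on parameters, and tameness is open.
\end{proof}

\subsection{Holomorphic fibers}
We use Gromov compactness and the following standard facts \cite{MS}.
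\begin{enumerate}[(F1)]
\item Distinct simple curves intersect positively. A simple sphere satisfies $c_1(E)=2+E\cdot E-2\delta$, where the integer $\delta\ge0$ vanishes exactly when $E$ is embedded. An embedded curve meeting $S=\{x=0\}$ with multiplicity $m\ge2$ is a graph $x=by^m+O(|y|^{m+1})$, with $b\neq0$, in coordinates that are $J$-linear at the point.
\item A nontrivial solution of the linearized normal equation has only isolated, positive zeros. Embedded spheres of square $-1$ or $0$ are unobstructed. The former persist uniquely as $J$ varies. The latter belong to local foliations that vary smoothly with $J$ \cite{HLS}.
\item For a generic family of $J$, configurations of distinct simple spheres with prescribed contact with $S$ are cut out transversely; see \cite[\S3.4]{MS} and \cite[\S\S6--7]{CM}. Each sphere contributes $2c_1-2$ to the index. An intersection with $S$ of multiplicity $m$ contributes $2-2m$, and a common point of two spheres on $S$ contributes $-2$. It suffices to perturb $J$ in an open set that all the spheres meet.
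\end{enumerate}

Let $F$ be the class of one of the spheres near $\partial X$, so that $F\cdot F=0$ and $c_1(F)=2$. Each sphere near $\partial X$ has intersection number zero with every closed surface. By (F1), a simple closed curve is therefore one of these spheres or misses a collar of $\partial X$. So the boundary does not affect compactness. No closed curve lies in $\Sigma\times\bD$, since $H_2(\Sigma\times\bD)=0$. So in (F3) we may perturb away from $S\cup\partial X$.

A \textbf{fiber} of $J$ is the image of a stable genus zero $J$-curve in the class $F$. It is \textbf{ordinary} if it is an embedded sphere transverse to $S$, and \textbf{special} otherwise.

\begin{lemma}\label{lem:fibers}
For every $J\in\cJ$, the fibers partition $X$, and only finitely many are special. Let $X^\circ$ be the complement of finitely many fibers that include all reducible ones. Then the fibers form a smooth $S^2$-bundle $X^\circ\to B^\circ$, and $S^\circ=S\cap X^\circ\to B^\circ$ is a proper branched cover with total branching
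\begin{equation}\label{eq:RH}
\tfrac12(F\cdot S)\,\chi(X^\circ)-\chi(S^\circ).
\end{equation}
\end{lemma}

\begin{proof}
Each component $E$ of a fiber has $E\cdot F=0$. By (F1), it is contained in or disjoint from any other fiber. Since fibers are connected, distinct fibers are disjoint. The same equation shows that the components of a reducible fiber have negative square. They are thus determined by their classes, and Gromov compactness leaves finitely many of them.

An irreducible fiber is not a double cover, since $c_1(E)=1$ and $E\cdot E=0$ would contradict (F1). So it is simple, and hence embedded. In the complement of the reducible fibers, which is connected, the union of the irreducible fibers is nonempty, open by (F2), and closed by compactness. This gives the partition and the bundle.

The projection of $S^\circ$ is a proper branched cover of degree $F\cdot S$ by (F1). Both surfaces have finite type, and $\chi(X^\circ)=2\chi(B^\circ)$. The Riemann--Hurwitz formula gives \eqref{eq:RH}, and with it the finiteness of the set of special fibers.
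\end{proof}

The next lemma allows us to change $J$ freely as long as we keep its special fibers.

\begin{lemma}\label{lem:rigid}
Let $(\omega,J),(\omega,J')\in\cJ$. If every special fiber of $J$ is a fiber of $J'$, then $J'$ has no other special fibers.
\end{lemma}

\begin{proof}
Let $X^\circ$ be the complement of the special fibers of $J$. It is an $S^2$-bundle over a connected surface with boundary, so $H_2(X^\circ;\Z)=\Z F$. Any other fiber of $J'$ lies in $X^\circ$, and is irreducible because its components have positive area. The number \eqref{eq:RH} is zero for $J$, and it is the same for $J'$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%
\section{Singular and exotic fibers in families}\label{sec:families}
%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Generic families}
Call a fiber \textbf{nodal} if it consists of two embedded $(-1)$-spheres that cross once. It is \textbf{singular} if, moreover, both spheres are transverse to $S$ and the node lies off $S$. A fiber is \textbf{exotic} if it is an embedded sphere with exactly one tangency to $S$, of multiplicity two. A \textbf{degenerate} fiber is one of the following, with no further tangencies to $S$ and no further nodes on $S$:
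\begin{enumerate}[(a)]
\item a chain $E\cup Z\cup E'$ of embedded spheres of squares $-1,-2,-1$;
\item a nodal fiber with one tangency of multiplicity two;
\item an embedded sphere with two tangencies of multiplicity two;
\item an embedded sphere with one tangency of multiplicity three;
\item a nodal fiber whose node lies on $S$.
\end{enumerate}
Types (a)--(c) correspond to Definition~\ref{def:collision}(i), type (d) to (ii), and type (e) to (iii).

Let $\cJ^0\subset\cJ$ be the subspace where all special fibers are singular or exotic. Let $\cJ^1$ be the subspace where this holds except for one degenerate fiber. That fiber determines a configuration of index $-2$: the sphere $Z$ in (a), the tangent sphere with its tangencies in (b)--(d), and the two spheres with their common point on $S$ in (e).

\begin{lemma}\label{lem:stable}
The subspace $\cJ^0$ is open. In a family in $\cJ^0$, the special fibers and their nodes and tangencies vary smoothly.

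At $J\in\cJ^1$, the linearized equations of the degenerate configuration are injective, so their cokernel $O_J$ has dimension two. A structure near $J$ lies in $\cJ^0$ unless it has a nearby configuration of the same type.
\end{lemma}

\begin{proof}
Let $J_\nu\to J\in\cJ^0\cup\cJ^1$, and let fibers $F_\nu$ of $J_\nu$ converge to a fiber $F_\infty$. The components of $F_\infty$ are embedded and simply covered. So the convergence is smooth away from the nodes, and $F_\nu$ has at most as many components as $F_\infty$. If it has equally many, they converge smoothly. If $F_\nu$ has two components and $F_\infty$ is a chain, then both components have $c_1=1$, and $F_\nu$ is nodal by (F1). Finally, the intersection number with $S$ near each point of $F_\infty\cap S$ is conserved.

Going through the list, we find the following for large $\nu$. If $F_\infty$ is not degenerate, then $F_\nu$ is ordinary or has the type of $F_\infty$. If $F_\infty$ is degenerate, then $F_\nu$ is ordinary, singular, exotic, or of the type of $F_\infty$. This proves openness and the last assertion.

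Singular fibers persist by (F2). Tangencies are the zeros of the complex linear projection from $TS$ to the normal bundle of the fibers. A tangency of multiplicity two is a transverse zero, so it persists too. By the previous paragraph, no other special fibers appear.

It remains to prove injectivity. By (F2), a sphere of negative square has no infinitesimal deformation. A nonzero infinitesimal deformation of a sphere of square zero vanishes nowhere, so it cannot preserve a tangency to $S$. The marked points cannot move either, because the orders of contact are exactly the prescribed ones.
\end{proof}

A two-parameter family through $J\in\cJ^1$ is \textbf{transverse} if its tangent plane maps isomorphically to $O_J$. By Lemma~\ref{lem:stable} and the inverse function theorem, a small punctured disk around $J$ in such a family lies in $\cJ^0$. We call its boundary a \textbf{meridian}.

\begin{proposition}\label{prop:generic}
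Consider a family in $\cJ$ over a disk of dimension $d\le2$, with boundary in $\cJ^0$. After a perturbation relative to the boundary, it lies in $\cJ^0$ if $d\le1$. If $d=2$, it lies in $\cJ^0$ except at finitely many points, where it meets $\cJ^1$ transversely.
\end{proposition}

\begin{proof}
By (F3), we may assume that every configuration has index at least $-d$. All indices are even.

A component of a reducible fiber has negative square, so it has $c_1\le1$ by (F1). It is an embedded $(-1)$-sphere if $c_1=1$, and an embedded $(-2)$-sphere if $c_1=0$. The index bound excludes $c_1<0$ and allows at most one component $Z$ with $c_1=0$. If there is none, then $c_1(F)=2$ and $F\cdot E=0$ show that the fiber is nodal.

Otherwise $F=2E+mZ$ or $F=E+E'+mZ$. In the first case, $F\cdot E=F\cdot Z=0$ gives $m^2=2$, which is impossible. In the second case,
\[
E\cdot E'+m\,E\cdot Z=1=E\cdot E'+m\,E'\cdot Z .
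\]
Connectedness then forces $E\cdot E'=0$ and $m=E\cdot Z=E'\cdot Z=1$. So the fiber is a chain.

Now count the conditions along $S$. A special fiber that is neither singular nor exotic contains a configuration of index at most $-2$. It contains one of index at most $-4$ unless it has one of the types (a)--(e). The indices of different fibers add. So the family lies in $\cJ^0$ if $d\le1$, and in $\cJ^0\cup\cJ^1$ if $d=2$. The parameters in $\cJ^1$ form a closed set, and this set is discrete by transversality.
\end{proof}

\subsection{Local models in families}
The fibers of $J\in\cJ^0$ need not have the smooth local models of Definition~\ref{def:ruling}. We correct this without moving the special fibers. Let $\cT$ be the space of triples $(\omega,J,\Pi)$, where $(\omega,J)\in\cJ$, the ruling $\Pi$ is compatible with $\omega$, and $J$ is adapted to $\Pi$. By Lemma~\ref{lem:fibers}, the fibers of $J$ are then exactly those of $\Pi$. So $\cT\subset\cJ^0$.

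\begin{proposition}\label{prop:models}
The inclusion $\cT\subset\cJ^0$ is a weak equivalence. Moreover, each $(\omega,J)\in\cJ^1$ is joined in $\cJ^1$, with $\omega$ and the special fibers fixed, to a structure adapted to a degenerate ruling that is compatible with $\omega$.
\end{proposition}

\begin{proof}
Consider a family in $\cJ^0$ over a disk with boundary in $\cT$, or a single element of $\cJ^1$. By Lemma~\ref{lem:stable}, the special fibers vary smoothly.

\textbf{Step 1 (charts).} Call an oriented chart at a node or tangency \emph{normal} if it puts the fiber and $S$, with their orientations, in the position they have in the local model. At a node we also require the chart to be $J$-linear at the origin.

At a node, we straighten the two branches to the axes. In type (e), the surface $S$ is then the graph of a diffeomorphism with complex linear differential. A change of the coordinate $y$ makes it the diagonal.

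At a tangency of multiplicity $m\in\{2,3\}$, (F1) gives coordinates with $S=\{x=0\}$ and fiber $x=-y^m+O(|y|^{m+1})$. If $m=3$, a substitution $y\mapsto y+b\bar y^2$ removes the monomial $y^2\bar y^2$. Every other monomial of degree greater than $m$ is divisible by $y^m$ or $\bar y^m$. By Taylor's theorem, the fiber is $x=-L_y(y^m)$, where $L_y$ is real linear, smooth in $y$, and $L_0=1$. Replacing $x$ by $L_y^{-1}x$ gives a normal chart.

These constructions work with parameters, so there is a family of normal charts over the disk. By Remark~\ref{rem:rescale}, the charts in which a given ruling has its model form are weakly equivalent to all normal charts. We may therefore assume that, over the boundary of the disk, our charts are model charts for the given rulings.

\textbf{Step 2 (local rulings).} In each normal chart, the local model defines a complex valued function $f$. Its differential trivializes the normal bundle of each fiber component $E$ on a punctured neighborhood of the special points. The obstruction to extending this oriented trivialization over the rest of $E$ is
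\[
E\cdot E+\#\{\text{nodes on }E\}=0 .
\]
For a singular or exotic fiber, the rest of $E$ is a disk. The space of extensions is then weakly contractible, because $GL_2^+(\R)\simeq S^1$. Given the trivialization, the extensions of $f$ to a germ along the fiber, vanishing on the fiber and having this differential, form a nonempty convex set.

We obtain functions $f$ near all special fibers, which define the given rulings over the boundary of the disk. On a small enough neighborhood, the regular level sets of $f$ are spheres in the class $F$, and $f$ is a possibly degenerate ruling compatible with $\omega$. This uses that $\omega$ is positive on the special fiber and tames $i$ at its nodes, and that the fiber meets $S$ positively.

\textbf{Step 3 (global rulings).} Lemma~\ref{lem:J} gives structures $J'$ adapted to these local rulings, with $J'=J$ over the boundary of the disk. By Lemma~\ref{lem:rigid}, $J'$ has the same special fibers as $J$. Its fibers form a smooth bundle away from them and are the level sets of $f$ near them. Using the functions $f$ as charts on the space of fibers, we get a family of rulings, or a degenerate ruling. The canonical path from $J$ to $J'$ keeps the special fibers holomorphic. By Lemma~\ref{lem:rigid} again, it stays in $\cJ^0$, respectively in $\cJ^1$.
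\end{proof}

\subsection{Collisions are meridians}
Let $\Pi_0$ be a degenerate ruling compatible with $\omega\in\cX(A)$. Lemma~\ref{lem:J} gives a smooth family $J_u$ of tame structures adapted to $\Pi_u$, for $|u|\le\delta$. We call the loop $|u|=\delta$ in $\cT$ a \textbf{collision loop}.

\begin{lemma}\label{lem:transverse}
The family $J_u$ is transverse to $\cJ^1$ at $u=0$.
\end{lemma}

\begin{proof}
We must show that the degenerate configuration has no first order deformation in a direction $\dot u\ne0$. In types (b)--(e) its spheres are unobstructed, and their deformations are components of fibers of $\Pi_u$. So we can read off the answer from the unfolding. In (b) and (c), the two special values separate with speed $\dot u$. In (d), the equations $3y^2+u=6y=0$ force $\dot u=0$. In (e), the node $(0,-u)$ leaves $S$ with nonzero speed.

In type (a), let $q_1,q_2\in Z$ be the nodes, with $\rho=1$ near $q_1$ and $\rho=0$ near $q_2$. Suppose that a normal field $\nu$ along $Z$ solves the linearized equation for the direction $\dot u$. On $Z\setminus\{q_1,q_2\}$, the holomorphic surfaces $\Pi_u^{-1}(0)$ give a second solution $\nu_0$, determined by $d\Pi_0(\nu_0)=-\dot u\rho$. It vanishes near $q_2$. Near $q_1$, where $Z=\{y=0\}$, it equals $-(\dot u/x)\partial_y$. Thus $\nu-\nu_0$ solves the homogeneous equation on $Z\setminus\{q_1\}$ and has winding number $-1$ around $q_1$. Its zeros are positive by (F2). So $Z\cdot Z\ge-1$, a contradiction.
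\end{proof}

\begin{proposition}\label{prop:pi1}
The inclusion $\cJ^0\subset\cJ$ is bijective on $\pi_0$ and surjective on $\pi_1$. Its kernel on $\pi_1$ is generated by the loops that are freely homotopic to collision loops.
\end{proposition}

\begin{proof}
Proposition~\ref{prop:generic} gives the first statement, and shows that the kernel is generated by loops freely homotopic to meridians. Collision loops bound disks in $\cJ$. It remains to compare a meridian at $J\in\cJ^1$ with a collision loop. Since tameness is open, we may assume that $\omega$ is constant on the meridian disk.

Proposition~\ref{prop:models} joins $J$ in $\cJ^1$ to the center $J_0$ of a family $J_u$ as above. That family is transverse by Lemma~\ref{lem:transverse}. Along the path, the cokernels $O$ form a bundle of rank two, and the variations of the almost complex structure map onto it, as in (F3). The linear maps from $\R^2$ to these variations that project isomorphically to $O$, with a given orientation, form a connected set. So, possibly after reversing its orientation, the meridian disk is joined to the disk $J_u$ through transverse disks. Here the retraction $j$ of Lemma~\ref{lem:J} turns variations into actual families. By Lemma~\ref{lem:stable}, small circles in these disks give a free homotopy in $\cJ^0$.
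\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%
\section{Construction of fillings}\label{sec:construction}
%%%%%%%%%%%%%%%%%%%%%%%%

We first run the Thurston--Gompf construction while keeping the cohomology class on $W$ fixed. This is possible because the two forms that we add in large amounts are exact on $W$.

\begin{proposition}\label{prop:thurston}
Let $\Pi$ be a possibly degenerate ruling. The space of forms in $\cX(A)$ compatible with $\Pi$ is nonempty if and only if $A$ contains a class admissible for $\Pi$. In that case it is weakly contractible. Consequently $\cT\to\cR(A)$ is a weak equivalence.
\end{proposition}

\begin{proof}
The condition is necessary because fiber components have positive area. Let $\mathcal C$ be the set of closed forms that are compatible with $\Pi$ and satisfy all the conditions defining $\cX(A)$, except perhaps nondegeneracy and positivity on $S$. This set is convex.

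We claim that $\mathcal C$ is nonempty if $a\in A$ is admissible. Let $\zeta$ be a closed form on $X$ that represents $a$ on $W$ and equals $\eta_a$ near $H_1$. Let $\rho$ be a cutoff that equals $1$ near $H_1$ and is supported in a neighborhood identified with part of $U$. Then
\[
\zeta_c=\zeta+c\,d\big(\rho(\beta+\mu)\big)
\]
is smooth on $X$, equals $\omega_{a,c,c}$ near $H_1$, and represents $a$ on $W$. By Stokes' theorem, its integral over a closed surface $E$ is $\int_E\zeta+4\pi c\,E\cdot S$. For large $c$ this is positive on every fiber component.

As in the proof of \cite[Theorem 10.2.18]{GS}, each fiber has a neighborhood carrying a closed form that is positive on the fibers, tames $i$ at the nodes, and gives the components any prescribed positive areas. Prescribing the periods of $\zeta_c$, we can write this form as $\zeta_c+d\gamma_b$. Near $\partial X$ we take $\gamma_b=0$. For a subordinate partition of unity $\rho_b$ on $B$, consider
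\[
\zeta_c+d\textstyle\sum_b(\rho_b\circ\Pi)\gamma_b .
\]
On $\ker d\Pi$ it is a convex combination of the local forms. It has the same integrals as $\zeta_c$ over the components of $S$. So it lies in $\mathcal C$.

Now let $\omega_B$ be an area form on $B$ that equals $d(e^sd\varphi)$ near $\partial B$ and has total area $\int_Cd\varphi$. For $L\ge0$, adding $L\,\Pi^*\omega_B$ preserves $\mathcal C$, and replaces $k$ by $k+L$. For $\omega\in\mathcal C$ we have
\[
(\omega+L\,\Pi^*\omega_B)^2=\omega^2+2L\,\omega\wedge\Pi^*\omega_B .
\]
The form $\omega\wedge\Pi^*\omega_B$ is positive away from the nodes, and $\omega^2>0$ near the nodes. On $S$, the form $\Pi^*\omega_B$ is positive away from the special points. At those points $TS$ is tangent to the fiber or is a complex line at a node, so $\omega|_S>0$ nearby. Hence a large $L$ moves any family in $\mathcal C$ into $\cX(A)$, and forms that are already in $\cX(A)$ stay there for all $L\geq0$. This proves nonemptiness and weak contractibility.

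For the last statement, trivialize a family of rulings over a disk by Lemma~\ref{lem:ehresmann}. Then apply what we have just proved, followed by Lemma~\ref{lem:J}.
\end{proof}

When the class does not vanish on the spine, a different construction becomes available.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The group $H_2(\Sigma\times S^1)$ is generated by tori $\mathbb T=\ell\times S^1$, with $\ell$ a simple closed curve. Choose one with $\Omega(\mathbb T)\ne0$, and represent $\Omega$ by a form $\eta$ that restricts to an area form on $\mathbb T$. Let $\alpha$ be a Giroux form. Its Reeb field is tangent to $\mathbb T$, so $d\alpha|_{\mathbb T}=0$.

By (C), the given filling deforms to one whose form is $\eta+d(t\alpha)$ near the boundary. It then contains the symplectic torus $\{t\}\times\mathbb T$, which has trivial normal bundle. Take the symplectic sum \cite{Gom95} along this torus and a fiber of the elliptic surface $E(m)$, suitably scaled. The boundary is unchanged. The sum contains the exterior of a fiber of $E(m)$, so it has $b_2^+\ge2m-2$. Blowing down gives a minimal weak filling with the same boundary class and the same $b_2^+$.

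On the other hand, if $W$ has a ruling, then $X$ is a blow-up of an $S^2$-bundle over a surface with boundary. Its intersection form is negative semidefinite, so $b_2^+(W)=0$. Every strong filling has a ruling, by Propositions~\ref{prop:cap}, \ref{prop:generic} and~\ref{prop:models}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%
\section{Classifications of fillings and symplectomorphisms}\label{sec:classification}
%%%%%%%%%%%%%%%%%%%%%%%%

We have constructed a chain of maps
\begin{equation}\label{eq:chain}
\cR(A)\xleftarrow{\ \simeq\ }\cT\xrightarrow{\ \simeq\ }\cJ^0\subset\cJ\xrightarrow{\ \simeq\ }\cX(A)\simeq\cW(A).
\end{equation}
The four weak equivalences are given by Proposition~\ref{prop:thurston}, Proposition~\ref{prop:models}, Lemma~\ref{lem:J} and Proposition~\ref{prop:cap}. The inclusion is described by Proposition~\ref{prop:pi1}. The chain is natural under diffeomorphisms relative to $M$, and it is compatible with enlarging $A$ and $c_A$.

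\subsection{Fillings of planar spinal open books}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The chain gives a natural bijection $\pi_0\cW(A)\cong\pi_0\cR(A)$, and this defines $\Pi_\omega$. Taking $A=\{a\}$ proves (1). Statement (2) follows from (1) and Lemma~\ref{lem:completion}. The classes along a path of fillings lie in some compact convex set $A$, and so do any two classes vanishing on the spine. This proves the first part of (3).

Minimality is invariant under deformations of weak fillings. Indeed, an exceptional sphere persists along a generic path of tame structures that make the boundary pseudoconvex \cite{McD,NW}. If $\Pi_\omega$ is allowable, then $a=0$ is admissible. So $\omega$ deforms to an exact form, and it is minimal. If $\Pi_\omega$ is not allowable, then a compatible form has an exceptional sphere in $X\setminus S$. By the proof of Proposition~\ref{prop:cap}, an isotopy makes this form standard on some $H_\epsilon$ that misses the sphere. Removing $H_\epsilon$ gives a non-minimal filling in the deformation class of $\omega$.
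\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:magnetic}]
By Theorem~\ref{thm:A} and (C), the form $\omega$ deforms to a minimal strong filling through fillings that are exact on the spine. By Theorem~\ref{thm:BRW} and Gray's theorem, it deforms further to a Stein filling $\omega_{\rm St}$ of $\xi$. For large $R$, the forms $R\omega_{\rm St}+\tau\zeta$ with $0\le\tau\le1$ are weak fillings, exact on the spine. So $R\omega_{\rm St}+\zeta$ has the same ruling and the same class as $\omega$. Apply Theorem~\ref{thm:A}(2).
\end{proof}

\subsection{Symplectic mapping class groups}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Take $A=\{a\}$. The part of \eqref{eq:chain} from $\cR(A)$ to $\cX(A)$ is $\cG_a$-equivariant, and the rest is $G_a$-equivariant. Lemmas~\ref{lem:moser} and~\ref{lem:ehresmann} therefore give
\[
\pi_0\Symp_c(\widehat W,\widehat\omega)\cong\pi_1^{\cG_a}(\cJ),\qquad \Gamma(\Pi,a)\cong\pi_1^{\cG_a}(\cJ^0).
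\]
By Proposition~\ref{prop:pi1} and \S\ref{subsec:families}, the second group maps onto the first, and the kernel is generated by the monodromies of collision loops. By Proposition~\ref{prop:thurston}, a degenerate ruling gives a collision loop exactly when $a$ is admissible for it. So the kernel is $\Lambda(\Pi,a)$.

Now suppose that $\Pi$ is allowable and $n=F\cdot S\ge3$. Let $g$ be an automorphism of $\Pi$ that covers a map $\bar g$ which is trivial in $\Mod(B,\Delta)$. We isotope $g$ to the identity through automorphisms. Isotopies of germs are extended, and isotopies of the base are lifted, as in Lemma~\ref{lem:ehresmann}.

Lifting an isotopy of $\bar g$ to $S$ shows that $g$ fixes $S\cap\Pi^{-1}(\Delta)$ pointwise. So $g$ preserves each fiber component over $\Delta$. By Remark~\ref{rem:rescale}, we may assume that $g$ is a linear symmetry near each special point. Then $\bar g$ is isotopic to the identity through maps that are complex linear near $\Delta$. This isotopy lifts, so we may assume $\bar g=\mathrm{id}$. Now $g|_S$ is a deck transformation fixing $\partial S$, so it is the identity. Hence $g$ is the identity near the branch points. Near a node it is $(vx,v^{-1}y)$, and we can deform $v$ to $1$.

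Near a special fiber, remove a model neighborhood of the special point. What remains is a trivial bundle of one or two disks, marked by $S$, and $g$ induces a pure braid on each disk. Together these braids are trivial in the mapping class group of a nearby ordinary fiber, because $g$ is the identity near $\partial X$. We apply the description of the kernel of a subsurface inclusion in \cite[Theorem 3.18]{FM}. At an exotic fiber, the complementary disk has two marked points, so the braid is trivial. At a singular fiber both disks are marked, by allowability, so the braids are opposite powers of the boundary twists. We remove them using the loop of symmetries $(e^{i\theta}x,e^{-i\theta}y)$. Thus we can make $g$ the identity near all special fibers.

Finally, $g$ is a section of a bundle over $B\setminus\Delta$, trivial near $\partial B\cup\Delta$. The fiber of this bundle is the identity component of the diffeomorphism group of a sphere with $n$ marked points. This is contractible for $n\ge3$ \cite{EE}, so $g$ is isotopic to the identity.
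\end{proof}

\subsection{Planar open books}

\begin{proof}[Proof of Theorem~\ref{thm:planar}]
Capping the fibers gives an allowable ruling over the disk in which $S$ is a union of sections. The usual Liouville form is a fiberwise Liouville form, standard near the boundary, plus a large multiple of $\beta$. Its differential extends over the cap to a compatible form in $\cX(\{0\})$. So this is the ruling of the given filling.

By Theorem~\ref{thm:C}, the group $\Gamma(\Pi,0)$ embeds in $\Br_m$. Its elements fix a fiber over $\partial B$, so the image lies in $\Stab(c_1,\dots,c_m)$. Conversely, a Lefschetz fibration is determined by its vanishing cycles \cite{Kas}. So a braid in the stabilizer lifts to an automorphism that fixes the reference page and the trivialization of the horizontal boundary (compare \cite[\S3]{Hay}). Over $\partial B$ this lift is a loop of diffeomorphisms of the page relative to its boundary, and such a loop is contractible \cite{ES}. We can thus make the lift the identity near $\partial X$. It lies in $\cG$ because the components of $S$ are disks. Hence $\Gamma(\Pi,0)=\Stab(c_1,\dots,c_m)$.

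There are no branch points, so all collisions have type (a), and the two colliding vanishing cycles are disjoint. Conversely, let $\delta$ be an arc with disjoint vanishing cycles. Choose a system of vanishing paths in which they are adjacent, and build the fibration with the same cycles and these two nodes in one fiber. Its unfolding is isomorphic to $\Pi$, with the short arc going to $\delta$. The class $0$ is admissible for this degenerate ruling exactly when the middle sphere meets $S$, that is, when the two cycles are not isotopic. This proves the formula.

If the $c_i$ are pairwise disjoint, the Hurwitz action only permutes them. Color the critical values by isotopy class. The stabilizer is then the fundamental group of the space of colored configurations in the disk. This space is obtained from the product of the $r$ unordered configuration spaces by removing the diagonals where different colors meet. The $\sigma_\delta^2$ are the meridians of those diagonals, so the quotient is $\Br_{m_1}\times\dots\times\Br_{m_r}$.
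\end{proof}

\end{document}
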